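\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fW}{\mathfrak W}\newcommand{\fd}{\mathfrak d}
\newcommand{\bE}{\mathbf E}\newcommand{\F}{\mathbf F}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
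\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Den}{Den}\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\U}{U}

\title{The higher Siegel--Weil formula for unitary groups in arbitrary corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define arithmetic volumes for all special cycles of virtual dimension zero on moduli stacks of Hermitian shtukas, proper or not. We prove that they are the higher central derivatives of the Fourier coefficients of the Siegel--Eisenstein series. This extends the higher Siegel--Weil formula, previously known in corank zero and one, to every Fourier coefficient. As an application we obtain a regularized inner product formula, in every even rank, for the higher derivatives of standard $L$-functions.
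\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The higher Siegel--Weil formula}
Let $\nu\colon X'\to X$ be an \'etale double cover of smooth, projective, geometrically connected curves over $k=\F_q$, with $q$ odd. Let $\sigma$ be its involution and $\eta$ its quadratic character. Put $\gamma=g(X)-1$. For a vector bundle $V$ on $X'$ write
\[
V^\dagger=\sigma^*V^*\otimes\omega_{X'},\qquad d(V)=2\gamma\rk V-\deg V.
\]

Let $\Sht^r_{\U(n)}$ be the moduli stack of rank $n$ Hermitian shtukas with $r$ legs. To a rank $n$ bundle $\cE$ and a Hermitian map $a\colon\cE\to\cE^\dagger$, Feng, Yun and Zhang \cite{FYZ24,FYZ25} attach a special cycle $\cZ^r_\cE(a)\to\Sht^r_{\U(n)}$ with a virtual class of dimension zero. The same pair indexes a Fourier coefficient $E_a(\cE,s)$ of the unramified Siegel--Eisenstein series on $\U(n,n)$. The series is formed with an unramified character $\chi$ extending $\eta^n$. Set
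\[
\bE_a(\cE,s)=\frac{q^{\frac n2d(\cE)+2n\gamma s}}{\chi(\det\cE)}\prod_{l=1}^nL(2s+l,\eta^l)\cdot E_a(\cE,s),
\qquad \fd^r=\frac1{(\log q)^r}\Big(\frac d{ds}\Big)^r\Big|_{s=0}.
\]
The \emph{higher Siegel--Weil formula} is the identity
\begin{equation}\label{eq:HSW}
\deg[\cZ^r_\cE(a)]=\fd^r\,\bE_a(\cE,s).
\end{equation}
It was proved for non-singular $a$ in \cite{FYZ24}, and for $a$ of corank one by Feng, Howard and Mkrtchyan \cite{FHM25}. In these two cases the cycle is proper. In higher corank properness is not expected, and even a formulation of \eqref{eq:HSW} has been missing \cite[Remark 1.1.2]{FHM25}. The modularity of higher theta series \cite{FYZ26b} does not supply one, since a class in the Chow group of a non-proper stack has no degree.

This problem was a motivation for the theory of arithmetic volumes in \cite{FYZ26a}, which has been extended to other coweights in \cite{WW26}. There an integral of Chern classes over the whole stack of shtukas is regularized as a trace on the cohomology of $\Bun_G$. For unitary groups this accounts for one component of $\cZ^r_\cE(0)$. We treat all components of all the cycles $\cZ^r_\cE(a)$.

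\subsection{Arithmetic volumes of special cycles}

\subsubsection{Components}
Let $R=\ker a$ and let $p=\rk R$ be the corank of $a$. A point of $\cZ^r_\cE(a)$ includes maps from $\cE$ to the bundles of the shtuka. Their common kernel is a subbundle $K\subset R$, and it is locally constant. Thus
\[
\cZ^r_\cE(a)=\coprod_{K\subset R}\cZ^r_\cE(a)[K].
\]
Put $V=\cE/K$. By \cite[\S4]{FYZ25}, the virtual class of the $K$-component is the class of the injective locus in $\cZ^r_V(a)$, multiplied by $\prod_i c_{\rm top}(p_i^*\sigma^*K^*\otimes\cP_i)$. Here $p_i$ is the $i$th leg and $\cP_i$ is the $i$th tautological line bundle. We call
\[
e=\rk K-\rk(R/K)
\]
the \emph{excess} of the component. Components with $e<0$ are empty.

\subsubsection{The trace}
Let $M(V,a)$ be the stack of rank $n$ Hermitian bundles $\cF$ with an injection $V\hookrightarrow\cF$ that induces $a$. The Hecke correspondence and the above Chern class define an endomorphism $\Gamma_{\deg K}$ of $H^*_c(M(V,a))$; see \S\ref{ss:hecke}. Suppose that $e>0$. Following \cite[\S5.2]{FYZ26a}, we define
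\begin{equation}\label{eq:defvol}
\vol(\cZ^r_\cE(a)[K])=\Tr\big(\Gamma_{\deg K}^r\circ\Frob\mid H^*_c(M(V,a))\big).
\end{equation}
The trace is graded, and its terms are grouped by Frobenius weight. For non-singular $a$ we use the same formula, which then gives the degree.

\subsubsection{Boundary components}
The remaining components have $e=0$ and $K\ne0$. We call them \emph{boundary components}; they occur only in even corank. For them \eqref{eq:defvol} diverges logarithmically, already when $r=0$, and a renormalization is unavoidable.

We use a cut-off by proper cycles. Complete $V$ to a rank $n$ bundle $V\oplus\cN$ with $\cN$ very negative, and add up the degrees of the cycles attached to non-singular extensions of $a$ (see \S\ref{ss:approx}). After multiplication by $q^{n\deg\cN}$, the weight $w$ part of this sum is eventually a polynomial $p_w(y)$ in $y=-\deg\cN$ (Theorem \ref{th:poly}). When $e>0$, we prove that $\sum_wp_w(\deg K)$ is exactly the trace \eqref{eq:defvol}. For a boundary component we define
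\begin{equation}\label{eq:defbdy}
\vol(\cZ^r_\cE(a)[K])=\tfrac12\sum_wp_w(\deg K).
\end{equation}
The factor $\frac12$ is the ratio of the Tamagawa numbers of $\U(0)$ and $\U(e)$ for $e>0$. With this factor, the volume for $r=0$ is the finite part of the divergent mass of $M(V,a)(k)$ (Proposition \ref{p:finitepart}).

\subsubsection{The sum over components}
In corank at least two there are infinitely many $K$. We sum over them by analytic continuation:
\begin{equation}\label{eq:deftotal}
\vol(\cZ^r_\cE(a))=\Big(\sum_{K\subset R}\vol(\cZ^r_\cE(a)[K])\,q^{-z\deg(R/K)}\Big)\Big|_{z=0}.
\end{equation}

\subsection{Main results}
The Eisenstein series is a sum over Lagrangian subbundles. Let $f_K(s)$ be the contribution to $\bE_a(\cE,s)$ of those that meet $\cE$ in $K$. It is an explicit Euler product, given in \eqref{eq:fK}.

\begin{theorem}\label{th:component}
For every component with $e\ge0$, the series defining its volume converges absolutely, and
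\[
\vol(\cZ^r_\cE(a)[K])=\frac\tau2\,\fd^r\big(f_K(s)+f_K(-s)\big),\qquad
\tau=\begin{cases}2&e>0,\\1&e=0.\end{cases}
\]
\end{theorem}

\begin{theorem}\label{th:main}
Let $n\ge1$ and $r\ge0$. Let $\cE$ be a rank $n$ bundle on $X'$ and let $a\colon\cE\to\cE^\dagger$ be any Hermitian map. The series in \eqref{eq:deftotal} converges for $\Re z\gg0$. It continues to a meromorphic function that is regular at $z=0$, and
\[
\vol(\cZ^r_\cE(a))=\fd^r\,\bE_a(\cE,s).
\]
\end{theorem}

In particular, the generating series of these volumes is an automorphic form on $\U(n,n)$. Through the doubling method, Theorem \ref{th:main} gives an inner product formula for higher derivatives of standard $L$-functions (Corollary \ref{c:inner}).

\begin{remark}
In corank one, comparison with \cite[Theorem 1.1.1]{FHM25} shows that our volume is the degree. In any odd corank, only the traces \eqref{eq:defvol} enter. As in \cite{FYZ24}, both sides vanish for odd $r$.

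For $K=\cE$ and even $r$, Theorem \ref{th:component} gives
\[
2q^{n^2\gamma}\,\fd^r\Big(q^{(\deg\cE+2n\gamma)s}\prod_{l=1}^nL(2s+l,\eta^l)\Big).
\]
This is the volume computed in \cite[\S7.6]{FYZ26a}, obtained here without the Atiyah--Bott formula. The twist by $\omega_{X'}$ in our conventions shifts the exponent. Also, $\deg\cE$ enters with the sign opposite to the one displayed there. Our sign agrees with \cite{FHM25} when $n=1$.
\end{remark}

\subsection{Strategy}
We do not compute the cohomology of $M(V,a)$ directly. We approximate this stack by a proper family of non-singular Hitchin fibers, compatibly with Hecke operators (\S\ref{s:hitchin}). The theorem of \cite{FYZ24} turns the trace into an average of non-singular Fourier coefficients. We evaluate this average over all finite extensions of $k$, and so recover each Frobenius weight (\S\ref{s:volume}). Finally, the functional equation of Eisenstein series on $\mathrm{GL}_p$ shows that the terms $f_K(-s)$ supply the contribution of the subbundles $K$ whose components are empty (\S\ref{s:eis}).

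Approximating a stack of bundles by adding many sections goes back to Bifet--Ghione--Letizia \cite{BGL94}. Over number fields, Chen \cite{Che24} deduced corank one terms from non-singular ones by a different, local, limiting argument.

\section{Notation}

\subsection{Bundles}
We keep the notation of the Introduction. Let $F$ be the function field of $X$. Note that $\deg\omega_{X'}=4\gamma\ge0$. We write $\chi(X,-)$ and $\chi(-,-)$ for the Euler characteristic and the Euler form. The extreme Harder--Narasimhan slopes of a bundle are $\mu_{\min}$ and $\mu_{\max}$.

Let $V$ be a bundle of rank $m\le n$ on $X'$. Let $\cH_V$ be the bundle on $X$ of Hermitian maps $\sigma^*V^*\to V$. Then $\chi(X,\cH_V)=m\deg V-m^2\gamma$. The space of Hermitian forms $a\colon V\to V^\dagger$ is $H^0(X,\cH_V^*\otimes\omega_X)$. It is dual to $H^1(X,\cH_V)$ under the residue pairing $\langle a,b\rangle$.

For a pair $(V,a)$ we put
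\[
R_V=\ker a,\quad \ov V=V/R_V,\quad j=\rk R_V,\quad c=n-m,\quad e=c-j,\quad \kappa=(n^2-m^2)\gamma-c\deg V.
\]
For $V=\cE/K$, the number $e$ is the excess defined above.

\subsection{$L$-functions}
Write $L_l(T)=\prod_v(1-\eta(v)^lT^{\deg v})^{-1}$. Then $Z'(T)=L_0(T)L_1(T)$ is the zeta function of $X'$. Put
\[
\cL_e(T)=\prod_{l=1}^eL_l(q^{-l}T).
\]
For $e<0$, a product $\prod_{l=1}^e$ means the inverse of $\prod_{l=e+1}^0$. Fix a nontrivial character $\psi$ of $k$.

\subsection{Weights}\label{ss:weights}
Cohomology is geometric, with coefficients in $\ov{\mathbf Q}_\ell\cong\mathbf C$. Consider a stack locally of finite type over $k$, with affine stabilizers. We call it \emph{tame} if, for every $W$, it has a quasi-compact open substack whose complement has dimension less than $-W$.

The groups $H^i_c$ of a tame stack are finite-dimensional and vanish for $i\gg0$. They have weights at most $i$ \cite[Theorem 1.4]{Sun12}. So if $\Gamma$ is a graded endomorphism commuting with Frobenius, the graded trace of $\Gamma\circ\Frob$ on the weight $w$ part of $H_c^*$ is a finite sum. We denote it by $\Tr_w(\Gamma)$. The trace in \eqref{eq:defvol} means $\sum_w\Tr_w(\Gamma^r_{\deg K})$.

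We often extend scalars to $\F_Q$, where $Q=q^N$, and then replace $q$ by $Q$ in all formulas. The notation $O(-)$ refers to $Q\to\infty$. Let $\fW$ be the ring of functions
\[
\varphi(Q)=\sum_\alpha n_\alpha\alpha^N\qquad(n_\alpha\in\mathbf C),
\]
where the $\alpha$ are distinct Weil numbers, only finitely many lie above any given weight, and $\|\varphi\|:=\sum|n_\alpha\alpha|$ is finite. Put $\varphi_w=\sum_{|\alpha|=q^{w/2}}n_\alpha\alpha$. By linear independence of characters, $\varphi=O(Q^{-W})$ if and only if all weights occurring in $\varphi$ are at most $-2W$.

\section{Siegel series}

\subsection{The Euler product}
Let $b\in\bigoplus_v\cH_V(F_v)/\cH_V(\cO_v)$. The torsion sheaf $(b(\sigma^*V^*)+V)/V$ has cycle $\nu^*D_b$, for an effective divisor $D_b$ on $X$. Define
\[
B_{V,a}(T)=\sum_b\psi(\langle a,b\rangle)\,\eta(D_b)^n(q^{-n}T)^{\deg D_b},\qquad
\Lambda_{V,a}(T)=\cL_n(T)B_{V,a}(T)=\sum_{i\ge0}\lambda_i(V,a)T^i.
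\]
The $b$ with $\deg D_b=i$ are the points of a constructible subset of a vector bundle of rank $m^2i$ over $\mathrm{Sym}^iX$. The trace formula therefore shows that $\lambda_i\in\fW$. Counting terms gives
\begin{equation}\label{eq:trivial}
\lambda_i(V,a)=O(Q^{n^2i}),\qquad\text{uniformly in }(V,a).
\end{equation}

We have $B_{V,a}=\prod_v\beta_v(a;u_v)$, where $u_v=\eta(v)^n(q^{-n}T)^{\deg v}$ and $\beta_v(a;u)$ is the local Siegel series. Suppose that $a$ is non-singular. Write $\eta_v=\eta(v)$, and let $d_v$ be the valuation of $\det a$. Then, by \cite[\S2]{FYZ24},
\begin{equation}\label{eq:localden}
\beta_v(a;u)=\prod_{i=0}^{m-1}(1-\eta_v^iq_v^iu)\cdot\Den_v(\eta_v^mq_v^mu),
\end{equation}
where $\Den_v$ is a polynomial of degree $d_v$ satisfying $\Den_v(T)=(\eta_vT)^{d_v}\Den_v(1/T)$.

For arbitrary $a$, let $\Den_v$ refer to the non-singular form on $\ov V$, and put
\[
\Den^e(T)=\prod_v\Den_v(\eta_v^eT^{\deg v}).
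\]
This depends only on the parity of $e$. The divisor $\sum d_vv$ has degree $d(\ov V)$, and its class is a power of $\omega_X$ times a norm. We have $\eta(\omega_X)=1$, since this is the root number of $Z'/L_0$. Hence
\begin{equation}\label{eq:denFE}
\Den^e(T)=T^{d(\ov V)}\Den^e(1/T).
\end{equation}

The next lemma is classical; compare \cite[\S13]{Shi97}.

\begin{lemma}
If $R_1\subset R_V$ is a line subbundle, then
\begin{equation}\label{eq:recursion}
B_{V,a}(T)=\frac{Z'(q^{m-n}T)}{L_n(q^{-n}T)L_{n-1}(q^{1-n}T)}\,B_{V/R_1,a}(q^2T).
\end{equation}
Consequently, for every $(V,a)$,
\begin{equation}\label{eq:Lambda}
\Lambda_{V,a}(T)=\cL_e(T)\prod_{l=e+1}^{e+j}Z'(q^{-l}T)\cdot\Den^e(q^{-e}T).
\end{equation}
\end{lemma}

\begin{proof}
Work at one place and drop the subscript $v$. Let $N\gg0$ and $u=(\eta q)^{-N}$. Then $\beta(a;u)$ is the density of $m$-tuples with Gram matrix $a$ in the self-dual lattice of rank $N$.

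Choose a basis of $V$ whose last vector spans $R_1$. Write the last member of the tuple as a scalar $x$ times a primitive isotropic vector $y$. Scaling by $x$ multiplies the density by $|x|^{N-m}$, where the absolute value is that of the quadratic algebra. The sum over $x$ modulo units is $(1-q^mu)^{-1}(1-\eta q^mu)^{-1}$. Primitive isotropic vectors have density $(1-u)(1-\eta qu)$. The other $m-1$ vectors lie in $y^\perp$, and $y^\perp/y$ is self-dual of rank $N-2$. If $a'$ denotes the form on $V/R_1$, we obtain
\[
\beta(a;u)=\frac{(1-u)(1-\eta qu)}{(1-q^mu)(1-\eta q^mu)}\,\beta(a';q^2u).
\]
Both sides are analytic near $u=0$, so this is an identity of power series. It gives \eqref{eq:recursion}. Applying it $j$ times and then using \eqref{eq:localden} gives \eqref{eq:Lambda}.
\end{proof}

Apply \eqref{eq:Lambda} and \eqref{eq:trivial} to $\ov V$. We find that the coefficients of $\Den^e$ lie in $\fW$, and that
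\begin{equation}\label{eq:dentrivial}
\text{the coefficients of }\Den^e\text{ are }O(Q^C),\text{ with }C\text{ depending only on }n\text{ and }d(\ov V).
\end{equation}

\subsection{The polynomials $P_r$}
Suppose that $e\ge0$. By \eqref{eq:Lambda}, the denominator of $\Lambda_{V,a}$ is a product of factors $1-q^{-l}T$ with $l\ge1$, together with one factor $1-T$ if $e=0<j$. Hence
\begin{equation}\label{eq:decay}
\lambda_i=\lambda_\infty+\lambda_i',
\end{equation}
where $\lambda_\infty\in\fW$ vanishes unless $e=0<j$. The element $\lambda'_i\in\fW$ has weights at most $C-2i$ and norm at most $C(i+1)^Cq^{-i}$, for a constant $C$. Define
\begin{equation}\label{eq:Pr}
P_r(d)=\lambda_\infty\sum_{i=0}^d(d-2i)^r+\sum_{i\ge0}\lambda'_i\big((d-2i)^r+(2i-d)^r\big).
\end{equation}
For $d\ge0$ this is a polynomial in $d$ with coefficients in $\fW$, and we extend it to all $d$ as such. It vanishes for odd $r$. Since
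\[
\sum_{i=0}^dq^{(d-2i)s}=\frac{q^{ds}}{1-q^{-2s}}+\frac{q^{-ds}}{1-q^{2s}},
\]
its value at $Q=q$ is
\begin{equation}\label{eq:Prder}
P_r(d)=\fd^r\big(q^{ds}\Lambda_{V,a}(q^{-2s})+q^{-ds}\Lambda_{V,a}(q^{2s})\big).
\end{equation}

\subsection{Orthogonality}
\begin{lemma}\label{l:orth}
Let $\cN$ be a bundle with $\mu_{\max}(\cN)\le-\delta$. Suppose that $i<\delta$ and $i<\delta-\mu_{\max}(V)$. Average the coefficient of $T^i$ in $B_{V\oplus\cN,a_1}$ over all forms $a_1$ that extend $a$. The result is the coefficient of $T^i$ in $B_{V,a}$.
\end{lemma}

\begin{proof}
Let $\deg D_b=i$, and write $b$ in blocks $b_{11},b_{12},b_{21},b_{22}$. By Serre duality, the average of $\psi(\langle a_1,b\rangle)$ vanishes unless $b_{12}$ and $b_{22}$ are the polar parts of global rational maps. Assume that they are.

The rational map for $b_{22}$ is a section of $(\cN\otimes\sigma^*\cN)(\nu^*D_b)$. This bundle has negative slopes, so $b_{22}=0$. Thus the torsion sheaf defining $D_b$ has the image of $b_{12}$ as a subsheaf, and the image of $b_{21}$ as a quotient that kills this subsheaf. The two images have the same length, and the whole sheaf has length $2i$. So the image of $b_{12}$ has length at most $i$.

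The rational map $\sigma^*\cN^*\to V$ for $b_{12}$ is therefore regular on a subsheaf of colength at most $i$. That subsheaf has $\mu_{\min}\ge\delta-i>\mu_{\max}(V)$, so the map is zero. Only the terms with $b=b_{11}$ remain.
\end{proof}

\section{Hitchin stacks}\label{s:hitchin}

\subsection{Hecke operators}\label{ss:hecke}
Let $\Bun_{\U(n)}$ classify rank $n$ bundles with a Hermitian isomorphism $\cF\cong\cF^\dagger$. The Hecke stack $\Hk$ classifies points $x'\in X'$ together with modifications $\cF_0\supset\cF^\flat\subset\cF_1$. Here $\cF_0/\cF^\flat$ is a line at $x'$, and $\cP=\cF_1/\cF^\flat$ is a line at $\sigma x'$. Duality identifies $\cF_0/\cF^\flat$ with $\cP^{-1}$. The maps $h_0,h_1\colon\Hk\to\Bun_{\U(n)}$ are smooth and proper of relative dimension $n$.

Let $\cM_V$ be the stack of pairs $(\cF,t\colon V\to\cF)$. Let $\Hk_V$ classify a modification together with a map $V\to\cF^\flat$. It has proper maps $h_0,h_1$ to $\cM_V$.

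Inside $Y=\Hk\times_{h_1}\cM_V$, the stack $\Hk_V$ is the zero locus of a section of the rank $m$ bundle $V^*|_{\sigma x'}\otimes\cP$. Let $\epsilon$ be the localized Euler class of this section. Let $\xi$ be the pullback along $x'$ of the class of a point of $X'$. For $y\in\mathbf Z$ put
\[
\theta_y=c_1(\cP)^c-y\,\xi\,c_1(\cP)^{c-1},
\]
with $\theta_y=1$ if $c=0$. If $K$ has rank $c$ and degree $y$, then $\theta_y=c_{\rm top}(K^*|_{\sigma x'}\otimes\cP)$.

Let $M\subset\cM_V$ be locally closed with $h_0^{-1}M=h_1^{-1}M$. We define $\Gamma_y$ to be the composition
\[
H^i_c(M)\xrightarrow{h_0^*}H^i_c(\Hk_V|_M)\xrightarrow{\epsilon\,\theta_y}H^{i+2n}_c(Y|_M)(n)\xrightarrow{\int}H^i_c(M).
\]
It commutes with Frobenius and depends linearly on $y$. It is compatible with restriction to closed substacks and with extension by zero from open ones. When $c=0$ we denote it by $\Gamma$.

A modification preserves both the injectivity of $t$ and the form it induces on $V$. So the construction applies to $M(V,a)$. Since this form is preserved, the operator also comes from an endomorphism of the direct image complex on any space of forms. We write $M^{(n')}(V,a)$ for the analogous stack in which $\cF$ has rank $n'$.

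The following theorem is our input from \cite{FYZ24}.

\begin{theorem}[{\cite[Theorem 1.1, \S5, \S\S11--12]{FYZ24}}]\label{th:FYZ}
Let $V$ have rank $n$, let $a$ be non-singular, and put $d=d(V)$. Then $M(V,a)$ is the projective scheme of Lagrangian subsheaves of $\operatorname{coker}a$.
\begin{enumerate}
\item For all $r\ge 0$,
\[
\deg[\cZ^r_V(a)]=\Tr\big(\Gamma^r\circ\Frob\mid H^*(M(V,a))\big)=\sum_{i=0}^d(d-2i)^r\lambda_i(V,a).
\]
\item Let $\mathrm{Lagr}_{2d}\to\mathrm{Herm}_{2d}$ be the proper map whose fiber over a Hermitian torsion sheaf $\cQ$ is its scheme of Lagrangian subsheaves. The coefficients of the density polynomial of $\cQ$ are Frobenius traces on the stalks at $\cQ$ of summands of the direct image of the constant sheaf.
\end{enumerate}
\end{theorem}

The operator in \cite{FYZ24} is defined by the fundamental class of the Hecke correspondence in the family where $V$ and $a$ vary. In that family $\Hk_V$ is smooth of the expected dimension, so its fundamental class is $\epsilon$. That operator therefore restricts to $\Gamma$ on each fiber.

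Apply part (2) to each local summand of $\operatorname{coker}a$. The stack $\mathrm{Herm}_{2d}$ has finite type, so the stalks have bounded dimension. Also $M(V,a)$ is the product of the local schemes of Lagrangians. We obtain the following bound for non-singular $(V,a)$ of any rank $m$, and for either parity of $e$:
\begin{equation}\label{eq:denbound}
\text{the coefficients of }\Den^e\text{ are }O\big(Q^{\dim M^{(m)}(V,a)}\big).
\end{equation}
The implied constant is uniform when $d(V)$ is bounded.

\subsection{Dimension estimates}
For $(\cF,t)\in M(V,a)$, let $I\subset\cF$ be the saturation of $t(R_V)$. It is isotropic of rank $j$, and $t(V)\subset I^\perp$. So $\ov V$ embeds in the Hermitian bundle $\cF'=I^\perp/I$ of rank $n-2j$. In particular $M(V,a)$ is empty if $e<0$. Let $M_l$ be the stratum where $I/R_V$ has length $l$.

\begin{lemma}\label{l:dim}
Suppose that $e\ge0$. Each $M_l$ is tame, and
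\[
\dim M_l\le C-(e+j)\deg R_V-e\,l,
\]
where $C$ depends only on $n$, $j$ and $(\ov V,a)$. Hence $M(V,a)$ has finite dimension, and it is tame if $e>0$.
\end{lemma}

\begin{proof}
Let $\mathrm{Quot}_l$ be the scheme of bundles containing $R_V$ with colength $l$. It has dimension $jl$. Consider the map
\[
M_l\longrightarrow\mathrm{Quot}_l\times M^{(n-2j)}(\ov V,a).
\]
A point of the fiber is obtained in two steps. First we choose the extension $I^\perp$ of $\cF'$ by $I$, together with the map $t$. These choices form a torsor under the Picard stack $R\Hom(\cF'/\ov V,I)[1]$. Then we choose $\cF$. These choices form a torsor under the stack of torsors for the bundle of skew-Hermitian maps $I^\dagger\to I$. There are no obstructions on a curve. So the fibers have dimension
\begin{equation}\label{eq:fiberdim}
-\chi(\cF'/\ov V,I)-j\deg I+3j^2\gamma.
\end{equation}
Since $\cF'/\ov V$ has rank $e$ and fixed degree, this is $-(e+j)\deg I$ plus a constant. It remains to prove that $M(V,a)$ is tame when $a$ is non-singular.

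First consider $\Bun_{\U(n)}$, which has finite type for $n\le1$. Outside a sufficiently large quasi-compact open substack, $\cF$ has a line subbundle $I$ of large degree. Such an $I$ is isotropic. By the computation \eqref{eq:fiberdim} without $V$, the pairs $(\cF,I)$ form a stack of dimension at most $C-(n-1)\deg I$. So $\Bun_{\U(n)}$ is tame.

Now let $a$ be non-singular, and work over $\ov k$. Let $\Delta$ be the divisor of $\det a$ on $X'$, so that $V^\dagger\subset V(\Delta)$. Let $\cF_0\subset\cF$ be the orthogonal complement of $V$. Then $\cF_0\subset\cF_0^\dagger\subset\cF_0(\Delta)$. Every point of $X$ splits in $X'$, so there is a self-dual bundle $\cF_1$ between $\cF_0$ and $\cF_0^\dagger$. We then have
\[
V\oplus\cF_1(-\Delta)\subset\cF\subset V^\dagger\oplus\cF_1(\Delta).
\]
The pairs $(\cF_1,\cF)$ satisfying these inclusions form a stack that maps representably onto $M(V,a)$. This stack is of finite type over $\Bun_{\U(n-m)}$, with fibers of bounded dimension. Tameness follows.
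\end{proof}

\begin{lemma}\label{l:fiber}
Let $\cF$ be a Hermitian bundle of rank $n'\le n$, and let $\cN$ have rank at most $n$. If $\mu_{\min}(\cF)\ge\mu_{\max}(\cN)$ and $\cN$ is a sum of line bundles, then
\[
\dim\Hom(\cN,\cF)\le-n'\deg\cN+C_0,\qquad C_0=n^2(4\gamma+1).
\]
\end{lemma}

\begin{proof}
We have $\chi(\cN,\cF)=-n'\deg\cN$. The Serre dual of $\cN^*\otimes\cF$ has slopes at most $4\gamma$. So its space of sections has dimension at most $C_0$.
\end{proof}

\subsection{Proper approximations}\label{ss:approx}
Assume that $e\ge0$ and $c\ge1$. Fix a line bundle $\cO(1)$ of degree one on $X'$. Put
\[
\cN_1=\cO(-\delta_1)^{\oplus(c-1)},\quad \cN_2=\cO(-\delta_2),\quad \cN=\cN_1\oplus\cN_2,\quad V_1=V\oplus\cN_1,\quad V_2=V\oplus\cN.
\]
The phrase ``for $0\ll\delta_1\ll\delta_2$'' means that $\delta_1$ is large enough, and that $\delta_2$ is large enough in terms of $\delta_1$.

For $i=1,2$, let $A_i$ be the affine space of forms on $V_i$ that extend $a$. Put $\rho=-n\deg\cN$. For large $\delta_1,\delta_2$, Riemann--Roch gives
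\begin{equation}\label{eq:dimA}
\dim A_2=\rho+\kappa,\qquad\dim A_1=(n-1)(c-1)\delta_1+\text{constant}.
\end{equation}

Let $S_1\subset A_1$ be the open subset of forms of the largest possible rank. This rank is $n-1$ if $e>0$, and $n-2$ if $e=0$. Let $S_2\subset A_2$ consist of the non-singular forms whose restriction lies in $S_1$. (For $e=0$ the last condition is automatic.) Let
\[
\wt M\longrightarrow S_2
\]
be the proper family with fibers $M(V_2,a_2)$.

The codimension of $A_1\setminus S_1$ tends to infinity with $\delta_1$. Indeed, choose $W$ geometric points of $X$ at which $a$ has its generic rank. For large $\delta_1$, the values at these points of a form extending $a$ can be prescribed arbitrarily. A form outside $S_1$ satisfies a proper closed condition at each of them.

\begin{prop}\label{p:stab}
Suppose that $e>0$, and fix $W$. For $0\ll\delta_1\ll\delta_2$ and $i>-2W$, there is a Frobenius-equivariant isomorphism
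\[
H^{i+2\rho}_c(\wt M)(\rho)\cong H^i_c(M(V,a)).
\]
It carries $\Gamma$ to $(-1)^c\Gamma_y$, where $y=-\deg\cN$.
\end{prop}

\begin{proof}
Write $M=M(V,a)$, and consider the forgetful map $\wt M\to M$.

\emph{The fibers have dimension at most $\rho+C_0$.} Take a point of $\wt M$, and let $V_1^{\rm sat}\subset\cF$ be the saturation of $V_1$. It embeds in $(V_1^{\rm sat})^\dagger$, so its degree is at most $2\gamma(n-1)$. Thus $\cF/V_1^{\rm sat}$ is a line bundle of nonnegative degree. A quotient bundle of $\cF$ with all slopes less than $-\delta_1$ receives no map from $V_1$. It is therefore a quotient of this line bundle, hence zero. So $\mu_{\min}(\cF)\ge-\delta_1$, and Lemma \ref{l:fiber} applies.

\emph{The isomorphism.} By Lemma \ref{l:dim}, there is a quasi-compact open $U\subset M$ whose complement has dimension less than $-W-C_0$. Choose a quasi-compact open $U'$ containing both $U$ and $h_1h_0^{-1}U$. For large $\delta_1,\delta_2$, the spaces $\Hom(\cN,\cF)$ form a vector bundle $\cV$ of rank $\rho$ over $U'$. It contains $\wt M|_{U'}$ as an open substack.

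The complement has arbitrarily large codimension in every fiber of $\cV$. This follows by evaluating at many points, as above. Indeed, at a general point of $X$, a general extension of $t$ is injective on $V_2$ and induces a non-degenerate form on $V_1$, because $e>0$.

Consequently, for $i>-2W$, all the maps
\[
H_c^{i+2\rho}(\wt M)(\rho)\leftarrow H_c^{i+2\rho}(\wt M|_U)(\rho)\to H_c^{i+2\rho}(\cV|_U)(\rho)\xrightarrow{\int}H^i_c(U)\to H^i_c(M)
\]
are isomorphisms. The same holds with $U'$ in place of $U$.

\emph{The Hecke operators.} They map the groups for $U$ to those for $U'$, compatibly with extension by zero. So it suffices to examine integration along $\cV$. For large $\delta_1,\delta_2$, we have vector bundles
\[
\cV_0=\Hom(\cN,\cF_0)\ \supset\ \cV^\flat=\Hom(\cN,\cF^\flat)\ \subset\ \cV_1=\Hom(\cN,\cF_1)
\]
on the relevant part of the Hecke stack. The localized Euler class for $V_2$ is the product of the one for $V$ with the class of the subbundle $\cV^\flat\subset\cV_1$. Thus the Gysin map, followed by integration along $\cV_1$, is integration along $\cV^\flat$. For a compactly supported class $\alpha$ on $\cV_0$, the projection formula gives
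\[
\int_{\cV^\flat}\alpha=c_{\rm top}(\cV_0/\cV^\flat)\int_{\cV_0}\alpha.
\]
Finally $\cV_0/\cV^\flat=\cN^*|_{x'}\otimes\cP^{-1}$, and its top Chern class is $(-1)^c\theta_y$ with $y=-\deg\cN$.
\end{proof}

\section{Calculation of the arithmetic volume}\label{s:volume}

We keep the notation of \S\ref{ss:approx}. In particular, $e\ge0$ and $c\ge1$.

\subsection{Averages of non-singular coefficients}
\begin{prop}\label{p:avg}
Fix $W$. For $0\ll\delta_1\ll\delta_2$ and all $0\le i\le d(V_2)/2$,
\[
Q^{-\rho-\kappa}\sum_{a_2\in S_2(\F_Q)}\lambda_i(V_2,a_2)=\lambda_i(V,a)+O(Q^{-W}).
\]
\end{prop}

We first average over the entries involving $\cN_2$, and then over those involving $\cN_1$. The implied constants may depend on $\delta_1,\delta_2$ and $i$. Only the exponents need to be controlled.

\subsubsection{The last line bundle}
In this step, $C$ denotes constants independent of $\delta_2$. We have $i\le\delta_2/2+C$. Fix $a_1\in S_1(\F_Q)$. By Lemma \ref{l:orth}, the average of $\lambda_i(V_2,a_2)$ over \emph{all} extensions $a_2$ of $a_1$ is $\lambda_i(V_1,a_1)$. We claim that the singular extensions contribute $O(Q^{C-\delta_2/2})$ to this average, uniformly in $a_1$.

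Suppose first that $e>0$, so that $a_1$ is non-singular. The determinant of $a_2$ is an affine function of its last diagonal entry, with leading coefficient $\det a_1$. So the proportion of singular extensions is at most $Q^{-\delta_2}$. A singular $a_2$ has corank one. The quotient of $V_2$ by its kernel contains $V_1$, so $d(\ov V_2)\le d(V_1)$. By \eqref{eq:Lambda},
\[
\Lambda_{V_2,a_2}(T)=L_1(T)\Den^1(QT).
\]
This is a polynomial of bounded degree. Its coefficients are $O(Q^C)$ by \eqref{eq:dentrivial}, and the claim follows.

Now suppose that $e=0$, so that $R_1=\ker a_1$ is a line bundle. We have $V_1\twoheadrightarrow\ov V_1\hookrightarrow\ov V_1^\dagger\subset V_1^\dagger$. Hence $\ov V_1$ and $R_1$ range over bounded families. An extension $a_2$ is singular exactly when it pairs $R_1$ trivially with $\cN_2$. The singular extensions therefore form an affine subspace of codimension at least $\delta_2-C$. This subspace is the space of extensions of the form on $\ov V_1$ to $\ov V_1\oplus\cN_2$.

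Apply \eqref{eq:recursion} to $R_1\subset V_2$, then Lemma \ref{l:orth} to $\ov V_1$, and then \eqref{eq:recursion} to $R_1\subset V_1$. In degrees less than $\delta_2-C$, the average of $\Lambda_{V_2,a_2}$ over the singular extensions agrees with
\[
\frac{Z'(T)}{Z'(Q^{-1}T)}\Lambda_{V_1,a_1}(T)=Z'(T)\Den^0(T).
\]
Here $\Den^0$ belongs to $\ov V_1$. By \eqref{eq:dentrivial}, the coefficient of $T^i$ in this series is $O(Q^{C+i})$. The singular contribution is thus $O(Q^{C+i-\delta_2})$, which proves the claim.

\subsubsection{The remaining line bundles}
It is now enough to prove that, for $\delta_1\gg0$ and every $i\ge0$,
\begin{equation}\label{eq:step2}
\ov\lambda_i:=Q^{-\dim A_1}\sum_{a_1\in S_1(\F_Q)}\lambda_i(V_1,a_1)=\lambda_i(V,a)+O(Q^{-W}).
\end{equation}
There is nothing to prove if $c=1$, so let $c\ge2$. From now on, $C$ denotes constants independent of $\delta_1$ and $i$.

For any fixed $i_0$, equation \eqref{eq:step2} holds for all $i\le i_0$ once $\delta_1$ is large. This follows from Lemma \ref{l:orth}, the bound \eqref{eq:trivial}, and the fact that $A_1\setminus S_1$ has large codimension. In view of \eqref{eq:decay}, it remains to prove
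\begin{equation}\label{eq:tail}
\ov\lambda_i=O(Q^{C-i})\quad\text{if }e>0,\qquad\qquad \ov\lambda_i-\ov\lambda_{i-1}=O(Q^{C-i})\quad\text{if }e=0.
\end{equation}
One then takes $i_0>C+W$.

Suppose that $e>0$. By \eqref{eq:Lambda},
\[
\Lambda_{V_1,a_1}(T)=L_1(Q^{-1}T)\Den^1(Q^{-1}T).
\]
So \eqref{eq:denbound} bounds $\lambda_i(V_1,a_1)$ by $O(Q^{C-i+\dim M^{(n-1)}(V_1,a_1)})$.

Consider the family of schemes $M^{(n-1)}(V_1,a_1)$ over $S_1$. Its total space maps to $M^{(n-1)}(V,a)$, which has excess $e-1\ge0$ and so has finite dimension by Lemma \ref{l:dim}. On this family $V_1\to\cF$ is generically an isomorphism, so $\mu_{\min}(\cF)\ge-\delta_1$. By Lemma \ref{l:fiber} and \eqref{eq:dimA}, the total space has dimension at most $\dim A_1+C$. Stratifying $S_1$ by fiber dimension gives \eqref{eq:tail}.

Suppose that $e=0$, so that $j=c\ge2$. For $a_1\in S_1$, the line bundle $R_1=\ker a_1$ is the kernel of the pairing $R_V\to\cN_1^\dagger$. Stratify $S_1$ by the nonnegative integer
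\[
d_1=d(V_1/R_1)=\deg R_1+(j-1)\delta_1+\text{constant}.
\]
Over one stratum, consider the family of schemes $M^{(n-2)}(V_1/R_1,a_1)$. A point of its total space is determined by three choices.
\begin{itemize}
\item The line subbundle $R_1\subset R_V$. It varies in dimension at most $C-j\deg R_1$.
\item A point of $M^{(n-2)}(V/R_1,a)$. This stack has excess zero, and its dimension is at most $C+(j-1)\deg R_1$ by Lemma \ref{l:dim}.
\item A map $\cN_1\to\cF$. It varies in dimension at most $C+(n-2)(j-1)\delta_1$ by Lemma \ref{l:fiber}.
\end{itemize}
So the total space has dimension at most $\dim A_1+C-d_1$. By \eqref{eq:Lambda},
\[
(1-T)\Lambda_{V_1,a_1}(T)=(1-T)Z'(Q^{-1}T)\cdot\Den^0(T).
\]
The coefficient of $T^i$ in $(1-T)Z'(Q^{-1}T)$ is $O(Q^{C-i})$, and $\Den^0$ has degree $d_1$. By \eqref{eq:denbound}, the stratum contributes
\[
O\big(Q^{C-d_1-\max(0,\,i-d_1)}\big)=O(Q^{C-i})
\]
to $\ov\lambda_i-\ov\lambda_{i-1}$. There are finitely many strata. This proves \eqref{eq:tail}, and with it Proposition \ref{p:avg}. \qed

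\subsection{The volume formula}
By Theorem \ref{th:FYZ} and the trace formula on $S_2$,
\begin{equation}\label{eq:propertrace}
\Tr\big(\Gamma^r\circ\Frob_Q\mid H^*_c(\wt M)(\rho)\big)=Q^{-\rho}\sum_{a_2\in S_2(\F_Q)}\deg[\cZ^r_{V_2}(a_2)].
\end{equation}
The left side is an element of $\fW$. Its weight $w$ part is the quantity used in \eqref{eq:defbdy}.

\begin{theorem}\label{th:poly}
Define polynomials
\[
p_w(y)=\big(Q^\kappa P_r(y+2n\gamma-\deg V)\big)_w.
\]
\begin{enumerate}
\item Fix $w$. For $0\ll\delta_1\ll\delta_2$, the weight $w$ part of \eqref{eq:propertrace} equals $p_w(-\deg\cN)$.
\item If $e>0$, then $\Tr_w(\Gamma_y^r\mid H^*_c(M(V,a)))=p_w(y)$ for all $w$ and all $y\in\mathbf Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Put $d=d(V_2)=-\deg\cN+2n\gamma-\deg V$. By Theorem \ref{th:FYZ}, the function \eqref{eq:propertrace} equals
\[
Q^\kappa\sum_{i=0}^d(d-2i)^rC_i,
\]
where $C_i$ is the left side in Proposition \ref{p:avg}. By \eqref{eq:denFE} we have $C_i=C_{d-i}$. For $i\le d/2$ we have $C_i=\lambda_\infty+\lambda_i'+O(Q^{-W})$. The terms of \eqref{eq:Pr} involving $\lambda'_i$ with $i\ge d/2$ have weights at most $C-d$. Hence, for $0\ll\delta_1\ll\delta_2$,
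\[
\sum_{i=0}^d(d-2i)^rC_i=P_r(d)+O(Q^{-W}).
\]
Both sides lie in $\fW$. Take $W$ large in terms of $w$ and apply \S\ref{ss:weights}.

(2) The weight $w$ part of $H^i_c$ vanishes for $i<w$. So Proposition \ref{p:stab} and part (1) give the identity for infinitely many $y$, up to the sign $(-1)^{cr}$. The sign does not matter, since $P_r=0$ for odd $r$. Both sides are polynomials in $y$.
\end{proof}

For a subbundle $K\subset R$ and $V=\cE/K$, put
\begin{equation}\label{eq:fK}
f_K(s)=q^{\kappa}\,q^{(\deg K-\deg V+2n\gamma)s}\,\Lambda_{V,a}(q^{-2s}).
\end{equation}
In \S\ref{ss:fourier} we identify this with the function described in the Introduction.

\begin{proof}[Proof of Theorem \ref{th:component}]
If $K=0$ and $e\ge0$, then $a$ is non-singular. In this case $f_K$ is even, and the statement is Theorem \ref{th:FYZ}.

Otherwise, the coefficients of $P_r$ have finite norm, so $\sum_wp_w(\deg K)$ converges absolutely. By \eqref{eq:Prder}, its sum is $\fd^r(f_K(s)+f_K(-s))$. Now apply Theorem \ref{th:poly}(2) if $e>0$, and the definition \eqref{eq:defbdy} if $e=0$.
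\end{proof}

\subsection{The finite part}
We check that \eqref{eq:defbdy} has the expected meaning when there are no legs.

\begin{prop}\label{p:finitepart}
For a boundary component, $\vol(\cZ^0_\cE(a)[K])$ is the constant term at $s=0$ of
\[
\sum_{(\cF,t)\in M(V,a)(k)}\frac{q^{-s(2\deg I-\deg R-4j\gamma)}}{|\Aut(\cF,t)|},
\]
where $I\subset\cF$ is the saturation of the image of $R$.
\end{prop}

\begin{proof}
For $e=0$, the integer \eqref{eq:fiberdim} equals $\kappa-jl$. The fibers considered in Lemma \ref{l:dim} therefore have mass $q^{\kappa-jl}$. By Theorem \ref{th:FYZ}, the scheme $M^{(n-2j)}(\ov V,a)$ has $\Den^0(1)$ points. Also
\begin{equation}\label{eq:quot}
\sum_l|\mathrm{Quot}_l(k)|\,T^l=\prod_{i=0}^{j-1}Z'(q^iT).
\end{equation}
By \eqref{eq:Lambda}, the series in question is obtained from $f_K(s)$ by replacing the factor $q^{d(\ov V)s}\Den^0(q^{-2s})$ with its value at $s=0$. This factor is even in $s$, and the rest of $f_K$ has a simple pole. So the two constant terms agree. The constant term of $f_K$ is the value of $\frac12(f_K(s)+f_K(-s))$ at $s=0$.
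\end{proof}

\section{The higher Siegel--Weil formula}\label{s:eis}

\subsection{Fourier coefficients}\label{ss:fourier}
Fix a character $\chi$ of $\mathrm{Pic}(X')$ whose pullback to $\mathrm{Pic}(X)$ is $\eta^n$. One exists by \cite[Remark 2.1]{FYZ24}. For a skew-Hermitian bundle $\cG\cong\sigma^*\cG^*$ of rank $2n$, the Siegel--Eisenstein series is
\[
E(\cG,s)=\sum_{L\subset\cG\text{ Lagrangian}}\chi(\det L)\,q^{(s+n/2)\deg L}\qquad(\Re s\gg0).
\]
Bundles $\cG$ containing $\cE$ as a Lagrangian are classified by elements $\beta\in H^1(X,\cH_\cE)$. The Fourier coefficients are defined by
\[
E(\cG_\beta,s)=\sum_a\psi(\langle a,\beta\rangle)\,E_a(\cE,s).
\]

Fix a subbundle $K\subset\cE$, and let $V=\cE/K$ have rank $m$. Lagrangians $L$ with $L\cap\cE=K$ correspond to Lagrangians in $K^\perp/K$ that are generically transverse to $V$. Their contribution depends only on the image of $\beta$ in $H^1(X,\cH_V)$. So it affects the $a$th coefficient only if $K\subset\ker a$.

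Represent that image by an ad\`ele $\beta_V$. These Lagrangians are then the graphs of the elements $b\in\beta_V+\cH_V(F)$, and
\[
\deg L=\deg K-\deg V-2\deg D_b,\qquad\chi(\det L)=\chi(\det\cE)\,\eta(D_b)^n.
\]
When $\cH_V(\mathbf A)/\cH_V(F)$ has volume one, the integral ad\`eles have volume $q^{\chi(X,\cH_V)}$. Unfolding, the contribution of $K$ to $E_a(\cE,s)$ is
\[
\chi(\det\cE)\,q^{(s+n/2)(\deg K-\deg V)+m\deg V-m^2\gamma}\,B_{V,a}(q^{-2s}).
\]
After normalization this is \eqref{eq:fK}. Therefore
\begin{equation}\label{eq:cells}
\bE_a(\cE,s)=\sum_{j=0}^p\Phi_j(s),\qquad\Phi_j(s)=\sum_{\rk(R/K)=j}f_K(s)\qquad(\Re s\gg0).
\end{equation}

\subsection{Eisenstein series on $\mathrm{GL}_p$}
We may assume that $p\ge1$. The sums over $K$ are governed by the series
\[
\Eis_j(z)=\sum_{\rk(R/K)=j}q^{-z\deg(R/K)},\qquad \Eis^\natural_j(z)=q^{zj\deg R/p}\Eis_j(z).
\]
They converge for $\Re z>p$. Put
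\[
\wh L_l(z)=q^{\gamma z}L_l(q^{-z}),\qquad \wh\zeta(z)=\wh L_0(z)\wh L_1(z).
\]
These functions are invariant under $z\mapsto1-z$.

\begin{lemma}\label{l:GL}
The series $\Eis_j$ is a rational function of $q^{-z}$.
\begin{enumerate}
\item We have
\[
\prod_{i=0}^{j-1}\wh\zeta(z-i)\cdot\Eis_j^\natural(z)=\prod_{i=0}^{j-1}\wh\zeta(p-z-i)\cdot\Eis^\natural_{p-j}(p-z).
\]
\item If $2j\le p$, then $\Eis_j$ is regular at $z=p-j$.
\end{enumerate}
\end{lemma}

Over $\mathbf Q$, the poles of these series were determined in \cite{HM15}. We prove (2) by a Harder--Narasimhan recursion in the style of \cite{Rei03}.

\begin{proof}
(1) The function $\Eis_j^\natural$ is the spherical Eisenstein series on $\mathrm{GL}_p$ over $X'$ induced from the $z/p$ power of the modulus character of a maximal parabolic. Its functional equation \cite[Theorem 2.3]{BL24} reads
\[
\Eis_j^\natural(z)=c(z)\Eis^\natural_{p-j}(p-z).
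\]
The Gindikin--Karpelevich formula gives
\[
c(z)=\prod_{u=1}^j\prod_{v=1}^{p-j}\frac{\wh\zeta(z-u-v+1)}{\wh\zeta(z-u-v+2)}=\prod_{i=0}^{j-1}\frac{\wh\zeta(p-z-i)}{\wh\zeta(z-i)}.
\]

(2) Let $j\ge1$. Consider the bundles $I$ with $\mu_{\min}(I)\ge\mu_{\min}(R)$, including $I=0$. For a function $\varphi$ on such bundles put
\[
[\varphi]=\sum_I\frac{\varphi(I)}{|\Aut I|}\,x^I.
\]
Here the symbol $x^I$ depends only on the rank and degree of $I$, and $x^Ix^{I'}=q^{-\chi(I',I)}x^{I\oplus I'}$. Multiplication of these series corresponds to summing over extensions, with the first factor as the subbundle.

Let $h(I)=|\Hom(R,I)|$, and let $g(I)$ count the generically surjective maps $R\to I$. Saturating the image of a map shows that $[h]=[g][1]$.

Choose $\mu$ so large that $\mathrm{Ext}^1(R,I)=0$ whenever $\mu_{\min}(I)>\mu$. Let $U$ be the part of $[1]$ with $\mu_{\min}(I)>\mu$. Let $U'$ be obtained from $U$ by multiplying each $x^I$ by $q^{\chi(R,I)}$. The Harder--Narasimhan filtration gives $[1]=UU_0$ and $[h]=U'H_0$, where $U_0$ and $H_0$ have finitely many terms in each rank. Hence
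\begin{equation}\label{eq:hall}
[g]=U'H_0U_0^{-1}U^{-1}.
\end{equation}

In each rank, substitute $q^{-z\deg I}$ for $x^I$. Decompose the rank $i$ part of $U$ by Harder--Narasimhan type. Twisting the first few graded pieces, of total rank $b$, by $\cO(1)$ multiplies a term by $q^{-b(i-b)-bz}$. Every type arises uniquely by such twists from one of finitely many types. So the rank $i$ part of $U$ is rational in $q^{-z}$, with poles only on the lines $\Re z=-(i-b)$, $1\le b\le i$. For $U'$ these lines are translated by $p$.

The rank $j$ part of \eqref{eq:hall} is a finite sum of products. Suppose a factor of rank $i$ has total rank $A$ to its left and total rank $B$ to its right. The multiplication rule translates its poles by $A-B$. Since $A+B+i=j$, we have $|A-B-(i-b)|\le j-1$. So the rank $j$ part of $[g]$ is rational, and its poles satisfy
\[
|\Re z|\le j-1\qquad\text{or}\qquad|\Re z-p|\le j-1.
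\]
If $2j\le p$, then $z=p-j$ satisfies neither condition.

On the other hand, factor each generically surjective map through its image and use \eqref{eq:quot}. This identifies the rank $j$ part of $[g]$ with
\[
\Eis_j(z)\prod_{i=0}^{j-1}Z'(q^{i-z}).
\]
The zeta factors have no zero at $z=p-j$, so $\Eis_j$ is regular there.
\end{proof}

\begin{prop}\label{p:pairing}
We have $\Phi_{p-j}(s)=\Phi_j(-s)$.
\end{prop}

\begin{proof}
The terms of $\Phi_j$ have excess $e=p-2j$, and $\ov V=\ov\cE:=\cE/R$ for all of them. Put
\[
\wh D(z)=q^{d(\ov\cE)z/2}\Den^e(q^{-z}),\qquad\wh\cL_e(s)=\prod_{l=1}^e\wh L_l(l+2s).
\]
The function $\wh D$ is even by \eqref{eq:denFE}, and it does not depend on $j$.

Substitute \eqref{eq:Lambda} into \eqref{eq:fK}, using $\deg V=\deg\ov\cE+\deg(R/K)$ and $\deg K=\deg R-\deg(R/K)$. Summing over $K$ and collecting the powers of $q$ gives
\begin{equation}\label{eq:Phi}
\Phi_j(s)=C\,q^{(es-j(p-j))\deg R/p}\,\wh D(e+2s)\,\wh\cL_e(s)\prod_{l=e+1}^{e+j}\wh\zeta(l+2s)\cdot\Eis^\natural_j(p-j+2s).
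\end{equation}
Here the constant
\[
C=q^{\gamma p(n-p)+\gamma p(p-1)/2-p\deg\ov\cE/2}
\]
is independent of $j$ and $s$.

By symmetry we may assume that $e\ge0$. Replace $(j,e,s)$ by $(p-j,-e,-s)$. The first three factors in \eqref{eq:Phi} do not change. The functional equations of $\wh L_l$ give
\[
\wh\cL_{-e}(-s)\prod_{l=1-e}^{0}\wh\zeta(l-2s)=\prod_{l=1}^e\frac{\wh\zeta(l+2s)}{\wh L_{l-1}(l+2s)}=\wh\cL_e(s).
\]
What remains to be checked is
\[
\prod_{l=1}^j\wh\zeta(l-2s)\cdot\Eis^\natural_{p-j}(j-2s)=\prod_{l=e+1}^{e+j}\wh\zeta(l+2s)\cdot\Eis^\natural_j(p-j+2s).
\]
This is Lemma \ref{l:GL}(1) at $z=p-j+2s$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
For $p=0$ the theorem is Theorem \ref{th:FYZ}, so let $p\ge1$. Fix $j\le p/2$. Put $\tau_j=2$ if $2j<p$, and $\tau_j=1$ if $2j=p$. By \eqref{eq:Lambda} and \eqref{eq:fK},
\[
G_j(s,z):=\sum_{\rk(R/K)=j}f_K(s)\,q^{-z\deg(R/K)}=\phi_j(s)\Eis_j(p-j+2s+z).
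\]
Here $\phi_j$ is regular at $s=0$ if $2j<p$, and has at most a simple pole there if $2j=p$.

For $\Re z\gg0$, the sum converges uniformly for $s$ on a small circle about $0$. So Theorem \ref{th:component} gives
\[
\sum_{\rk(R/K)=j}\vol(\cZ^r_\cE(a)[K])\,q^{-z\deg(R/K)}=\frac{\tau_j}2\,\fd^r\big(G_j(s,z)+G_j(-s,z)\big).
\]
By Lemma \ref{l:GL}(2), the function $G_j(s,z)+G_j(-s,z)$ is holomorphic near $(0,0)$; a simple pole of $\phi_j$ cancels between the two terms. Its restriction to $z=0$ is $\Phi_j(s)+\Phi_j(-s)$. Therefore the series \eqref{eq:deftotal} is regular at $z=0$, and
\[
\vol(\cZ^r_\cE(a))=\fd^r\sum_{j\le p/2}\frac{\tau_j}2\big(\Phi_j(s)+\Phi_j(-s)\big)=\fd^r\sum_{j=0}^p\Phi_j(s)=\fd^r\,\bE_a(\cE,s).
\]
The second equality is Proposition \ref{p:pairing}, and the third is \eqref{eq:cells}. \qed

\section{An inner product formula}

\subsection{Higher theta series}
Let $n=2m$ and $\chi=1$. Let $\cG$ be a skew-Hermitian bundle of rank $2m$. Choose a Lagrangian $\cE\subset\cG$, with extension class $\beta$. Up to a constant, the higher theta series of \cite{FYZ25} is
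\[
\Theta^r(\cG,\cE)=q^{m\deg\cE}\sum_a\psi(\langle a,\beta\rangle)\,[\cZ^r_\cE(a)].
\]
It is a combination of cycles of middle dimension on $\Sht^r_{\U(n)}$.

By \cite{FYZ25}, the intersection of $[\cZ^r_{\cE_1}(a_1)]$ and $[\cZ^r_{\cE_2}(a_2)]$ is the sum of the classes $[\cZ^r_{\cE_1\oplus\cE_2}(a)]$, over the forms $a$ with diagonal blocks $a_1$ and $a_2$. We define the \emph{regularized intersection number} of the two cycles to be the sum of the corresponding volumes. We extend it to a sesquilinear pairing $\langle-,-\rangle$ on formal combinations of special cycles. We do not claim that this pairing factors through rational equivalence.

Let $\varphi$ be an everywhere unramified cuspidal Hecke eigenform on $\U(m,m)$. It is a finitely supported function of $\cG$. Let $L(s,\varphi)$ be its standard $L$-function, of degree $n$ over the function field of $X'$. Choose a Lagrangian $\cE_\cG$ in each $\cG$, and put
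\[
\vartheta^r(\varphi)=\sum_\cG\frac{\varphi(\cG)}{|\Aut\cG|}\,\Theta^r(\cG,\cE_\cG),\qquad\|\varphi\|^2=\sum_\cG\frac{|\varphi(\cG)|^2}{|\Aut\cG|}.
\]

\begin{cor}\label{c:inner}
For every $r\ge0$ and every choice of the Lagrangians,
\[
\langle\vartheta^r(\varphi),\vartheta^r(\varphi)\rangle=q^{n^2\gamma}\,\|\varphi\|^2\;\fd^r\big(q^{2n\gamma s}L(s+\tfrac12,\varphi)\big).
\]
\end{cor}

\begin{proof}
Let $\cG^-$ denote $\cG$ with its form negated. Apply Theorem \ref{th:main} to all forms on $\cE_1\oplus\cE_2$, and sum the Fourier series. This gives
\[
\langle\Theta^r(\cG_1,\cE_1),\Theta^r(\cG_2,\cE_2)\rangle=q^{n^2\gamma}\,\fd^r\big(q^{2n\gamma s}\cL_n(q^{-2s})\,E(\cG_1\oplus\cG_2^-,s)\big).
\]
The unramified doubling identity \cite{GPSR87,Li92} states that
\[
\sum_{\cG_1}\frac{\varphi(\cG_1)}{|\Aut\cG_1|}\,E(\cG_1\oplus\cG_2^-,s)=\frac{L(s+\frac12,\varphi)}{\cL_n(q^{-2s})}\,\varphi(\cG_2).
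\]
Multiply by $\ov{\varphi(\cG_2)}/|\Aut\cG_2|$ and sum over $\cG_2$.
\end{proof}

For $n=2$, the intersection of $\vartheta^r(\varphi)$ with a single proper special cycle is computed in \cite[\S1.2]{FHM25}. The self-intersection involves cycles of corank two even in that case.

\begin{thebibliography}{GPSR87}

\bibitem[BGL94]{BGL94} E.~Bifet, F.~Ghione and M.~Letizia, \emph{On the Abel--Jacobi map for divisors of higher rank on a curve}, Math. Ann. \textbf{299} (1994), 641--672.

\bibitem[BL24]{BL24} J.~Bernstein and E.~Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. \textbf{37} (2024), 187--234.

\bibitem[Che24]{Che24} R.~C.~Chen, \emph{Co-rank 1 arithmetic Siegel--Weil I--IV}, preprints, 2024.

\bibitem[FHM25]{FHM25} T.~Feng, B.~Howard and M.~Mkrtchyan, \emph{Higher Siegel--Weil formula for unitary groups II: corank one terms}, arXiv:2507.13473.

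\bibitem[FYZ24]{FYZ24} T.~Feng, Z.~Yun and W.~Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. \textbf{235} (2024), 569--668.

\bibitem[FYZ25]{FYZ25} T.~Feng, Z.~Yun and W.~Zhang, \emph{Higher theta series for unitary groups over function fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{58} (2025), 275--388.

\bibitem[FYZ26a]{FYZ26a} T.~Feng, Z.~Yun and W.~Zhang, \emph{Arithmetic volumes of moduli stacks of Shtukas}, arXiv:2601.18557.

\bibitem[FYZ26b]{FYZ26b} T.~Feng, Z.~Yun and W.~Zhang, \emph{Modularity of higher theta series III: proof of the modularity conjecture}, preprint, 2026.

\bibitem[GPSR87]{GPSR87} S.~Gelbart, I.~Piatetski-Shapiro and S.~Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math., vol.~1254, Springer, 1987.

\bibitem[HM15]{HM15} M.~Hanzer and G.~Mui\'c, \emph{On the images and poles of degenerate Eisenstein series for $GL(n,\mathbb A_{\mathbb Q})$ and $GL(n,\mathbb R)$}, Amer. J. Math. \textbf{137} (2015); arXiv:1302.0513.

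\bibitem[Li92]{Li92} J.-S.~Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. \textbf{428} (1992), 177--217.

\bibitem[Rei03]{Rei03} M.~Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. \textbf{152} (2003), 349--368.

\bibitem[Shi97]{Shi97} G.~Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conference Series in Mathematics, vol.~93, Amer. Math. Soc., 1997.

\bibitem[Sun12]{Sun12} S.~Sun, \emph{$L$-series of Artin stacks over finite fields}, Algebra Number Theory \textbf{6} (2012), 47--122.

\bibitem[WW26]{WW26} Z.~Wang and W.~Wei, \emph{Arithmetic volume of Shtukas and Langlands duality}, arXiv:2604.03763.

\end{thebibliography}

\end{document}
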